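\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[headings]{fullpage}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\reg}{\mathfrak{r}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spz}{sp}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\bk}{bk}
\theoremstyle{plain}
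\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Iwasawa lattices and $\varepsilon$-isomorphisms over arbitrary coefficient rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local $\eps$-isomorphism conjecture for \'etale $(\vp,\Gamma)$-modules of every rank over an arbitrary $p$-adically complete commutative ring, that is, on the whole Emerton--Gee stack, including the interpolation property at all de Rham points. Bellovin and Venjakob treated crystalline families over normal Cohen--Macaulay local rings, and the case of profinite coefficients is Kato's conjecture. The main ingredient is valid over any associative ring in which $p$ is nilpotent: Galois cohomology is the fibre at $\pi=0$ of a canonical perfect complex extending the $(\vp,\Gamma)$-module across the puncture. This also lifts the $\eps$-isomorphism from determinants to $K$-theory spectra.
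\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Local $\eps$-factors enter Iwasawa theory through functional equations: for a $p$-adic family of $L$-values to satisfy one, the local constants have to vary in the family too. At the prime $p$, Kato predicted that they do so once they are combined with $\Gamma$-factors and the Bloch--Kato exponential. His conjecture (see \cite[\S3.4]{FK}) asks for a functorial trivialisation of $\Det R\Gamma(\Qp,M)\cdot\Det M$, after an unramified extension of scalars, for each representation $M$ of $G_{\Qp}$ over a profinite ring. At de Rham points it should equal an explicit standard trivialisation $\eps^{\dR}$.

Kato settled the case of rank one (see \cite{Ven}). Twists of a crystalline representation were treated by Benois--Berger \cite{BB} and Loeffler--Venjakob--Zerbes \cite{LVZ}. Bellovin and Venjakob \cite{BV} extended this, for odd $p$, to crystalline families over a complete local ring which is $\Zp$-flat, normal and Cohen--Macaulay. Nakamura dealt with trianguline families over affinoid algebras \cite{Nak17a}, and the case of rank two is due to Nakamura \cite{Nak17b} and Rodrigues Jacinto \cite{RJ}. Ishida and Nakamura \cite{IN} reduced the conjecture for the cyclotomic deformation of a de Rham module to the case of a $p$-adic differential equation.

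In this article we remove the restrictions on the family, and also the requirement that the coefficient ring be profinite. Let $p$ be any prime, $A$ any $p$-adically complete commutative ring, and $D$ an \'etale $(\vp,\Gamma)$-module of rank $d$ over $A$. Such modules are the points of the stack $\mathcal X_d$ of Emerton and Gee \cite{EG}, and in general they do not come from Galois representations. The Herr complex $R\Gamma(D)$ takes the place of Galois cohomology, and an invertible $A$-module $\cL(D)\subset\det D$ takes that of $\Det M$. We construct (see Theorem \ref{thm:main}) an isomorphism
\[
\eps_{A,\xi}(D):\Det_A(0)\xrightarrow{\ \sim\ }\Det_AR\Gamma(D)\cdot\cL(D).
\]
It is compatible with base change, exact sequences, change of the basis $\xi$ of $\Zp(1)$ and Tate duality. It equals $\eps^{\dR}$ at every de Rham point, and these properties determine it.

For complete local $A$ with finite residue field this is Kato's conjecture. In particular the main theorem of \cite{BV} holds for every such ring and every family, crystalline or not (Corollary \ref{cor:BV}). The general statement goes beyond Kato's conjecture. Over a complete local ring the residual representation is constant and every line bundle is trivial, whereas on $\mathcal X_d$ even the triviality of the line bundle is part of the assertion. One consequence is that the Emerton--Gee stacks have trivial virtual canonical bundle (Corollary \ref{cor:stack}).

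The key ingredient is a replacement for the Wach modules of \cite{BV}, which exist only for crystalline families and need not commute with base change. For any \emph{associative} ring $A$ in which $p$ is nilpotent and any $D$, we construct (Theorem \ref{thm:lattice}) a perfect complex $\II(D)$ over $A[[\pi]]$ with
\[
\II(D)[1/\pi]\cong D,\qquad \II(D)/\pi\cong R\Gamma(D)[1].
\]
It is exact in $D$ and commutes with all base change. It yields an $\eps$-isomorphism at the level of $K$-theory spectra, and so a form of Tate's Euler characteristic formula in every $K$-group (Theorem \ref{thm:K}). For commutative $A$ we show that $\Det\II(D)=A[[\pi]]\otimes\cL(D)$ inside $\det D$, and $\eps_{A,\xi}(D)$ is this equality modulo $\pi$. For non-commutative $A$ we prove only the statements of section \ref{sec:cohomology}. We do not put them in the form of the non-commutative conjecture of \cite{FK}.

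Several ideas are taken from elsewhere. The map $U$ of section \ref{sec:families} is a case of Colmez's direct image under a local diffeomorphism \cite{Col}, constructed here for arbitrary coefficients. The plan of first trivialising $\det D^{\psi=0}$ and then descending to the Iwasawa algebra is Nakamura's \cite[\S2.3]{Nak17b}; he proposed to use Colmez's multiplicative convolution for it. Our descent rests on the density theorem of B\"ockle, Iyengar and Pa\v sk\=unas \cite{BIP2}. The use of highly ramified twists goes back to Deligne \cite{Del} and appears in this context in \cite{RJ}. The Gauss sum computation in Lemma \ref{lem:LT} is the one underlying the Lubin--Tate regulators and $\eps$-isomorphisms of \cite{SV,MSVW}.

The sections are arranged as follows. In section \ref{sec:families} we identify $D^{\psi=0}$ with $D$, and in section \ref{sec:cohomology} we construct $\II(D)$. In section \ref{sec:fibre} we pass to the Robba ring and characterise the expected trivialisation by its behaviour at the boundary of weight space. The $\eps$-isomorphism is constructed in section \ref{sec:construction} and compared with $\eps^{\dR}$ in section \ref{sec:dR}. Section \ref{sec:applications} contains applications, and section \ref{sec:nakamura} the comparison with Nakamura's isomorphisms.

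\section*{Notation and Conventions}

We fix a basis $\xi=(\xi_n)$ of $\Zp(1)$ and put $\pi=[\xi]-1$ and $t=\log(1+\pi)$. Let $\chi:\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)\to\Zp^\times$ be the cyclotomic character, of Hodge--Tate weight $1$. Put $\sigma_a=\chi^{-1}(a)$, and let $\Delta$ be the torsion subgroup of $\Gamma$. Let $\nu=1$ for odd $p$ and $\nu=2$ for $p=2$. For $n\ge\nu$ put
\[
\gamma_n=\sigma_{\exp(-p^n)},\qquad X_n=\gamma_n-1,\qquad X=X_\nu,
\]
so that $A[[\Gamma/\Delta]]=A[[X]]$.

By $L\subset\Cp$ we denote a finite extension of $\Qp$, enlarged when necessary, and by $\cO$ its ring of integers. Reciprocity maps send uniformisers to geometric Frobenius elements, and $\unr(\lambda)$ is the unramified character with value $\lambda$ on these. Determinants are graded line bundles. A trivialisation of $\Det C\cdot\cL$ is also regarded, compatibly with products, as an isomorphism $\cL\to\Det(C[1])$. For a complex $C$ we write $C/X$ for the cone of $X$.

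\section{Families of $(\vp,\Gamma)$-modules}\label{sec:families}

In this section and the next, $A$ is an associative ring with $p^lA=0$ for some $l\geq1$.

\begin{definition}
An \emph{\'etale $(\vp,\Gamma)$-module over $A$} is a finitely generated projective left $A((\pi))$-module $D$ with commuting semilinear actions of $\vp$ and $\Gamma$, such that $\vp^*D\to D$ is bijective and $\Gamma$ acts continuously for the $\pi$-adic topology.
\end{definition}

Over an $I$-adically complete ring with $p\in I$ we use compatible systems of such modules, and all constructions are obtained by passing to the limit. Over a commutative complete noetherian local ring $R$ with finite residue field, they are equivalent to families of $G_{\Qp}$-representations via $M\mapsto\D(M)$ \cite{Dee}.

Suppose that $A$ is commutative and that $D$ has rank $d$. By \cite[Proposition 7.2.17]{EG} or \cite{Pha}, there is a unique continuous character $\delta:\Qp^\times\to A^\times$ such that
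\[
\cL(D)=\{x\in\det D:\ \vp x=\delta(p)x,\ \sigma_ax=\delta(a)x\text{ for all }a\in\Zp^\times\}
\]
is an invertible $A$-module with $A((\pi))\otimes_A\cL(D)=\det D$. We give it degree $d$. For a family $M$ over $R$ and $\widetilde R=\widehat{\Z_p^{\rm nr}}\widehat\otimes R$ one has $\widetilde R\otimes\cL(\D(M))=\widetilde R\otimes\Det M$.

We return to general $A$. Realise $D$ as a direct summand of $A((\pi))^m$, and let $v$ be the restriction to $D$ of the $\pi$-adic valuation. We obtain generators $e_j$ and coordinates $\lambda_j$ with $x=\sum\lambda_j(x)e_j$. For an additive map $h$ put $v(h)=\inf_{x\ne0}(v(hx)-v(x))$, and call $h$ \emph{bounded} if $v(h)>-\infty$. In estimates, $C$ denotes a positive constant depending only on these data.

\begin{lemma}\label{lem:estimates}
\begin{enumerate}
\item $v(\vp x)\ge pv(x)-C$ and $v(\psi x)\ge v(x)/p-C$.
\item $v(\sigma-1)\to\infty$ as $\sigma\to1$ in $\Gamma$, and $v(\sigma)\ge-C$ for all $\sigma$. In particular $A[[X]]$ acts on $D$.
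\item The trace identifies $D_\Delta$ with $D^\Delta$. This module is the image of a bounded projector, and it is exact in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\vp(\pi^{p^{l-1}})=\pi^{p^l}$, it suffices to bound $v(\vp x)$ and $v(\psi x)$ from below when $v(x)\ge0$. For $\vp$, use $\vp x=\sum\vp(\lambda_j(x))\vp(e_j)$. The $\vp(e_j)$ generate the projective module $D$, so $x=\sum\lambda'_j(x)\vp(e_j)$ for suitable linear forms $\lambda_j'$. Then $\psi x=\sum\psi(\lambda'_j(x))e_j$.

(2) As $\sigma\to1$ we have $\sigma e_j\to e_j$ and $\sigma(\pi)/\pi\to1$, which gives the first claim. The second follows by using finitely many cosets. Finally $X^{p^{n-\nu+l}}=X_n^{p^l}$ on $D$, so $v(X^k)\to\infty$.

(3) As $\Delta$ acts faithfully on $\mathbf F_p((\pi))$, some $u\in(\Z/p^l)((\pi))$ has trace $1$. The map $x\mapsto\mathrm{Tr}(ux)$ is a functorial bounded projector onto $D^\Delta$, and $x=u\,\mathrm{Tr}(x)$ in $D_\Delta$.
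\end{proof}

For $n\ge\nu$ define an injection $j_n:D\to D^{\psi=0}$ and an automorphism $g_n$ of $D$ by
\[
j_n(y)=(1+\pi)^{-1}\vp^n(y),\qquad g_n=(1+\pi)^{(1-\exp(-p^n))/p^n}\gamma_n .
\]
Then $\gamma_nj_n=j_ng_n$ and $j_n\vp=j_{n+1}$, whence $g_n^p\vp=\vp g_{n+1}$. The exponent of $1+\pi$ in $g_n$ is $1$ modulo $p$ and tends to $1$. Therefore
\begin{equation}\label{eq:gn}
D=\bigoplus_{i=0}^{p-1}g_n^i\vp(D),\qquad v\bigl(g_n-(1+\pi)\bigr)\to\infty .
\end{equation}

\begin{proposition}\label{prop:U}
There is a unique sequence of bounded $A$-linear maps $U_n:D\to D$, $n\ge\nu$, with
\[
U_n(1+\pi)=g_nU_n,\qquad U_n\vp=\vp U_{n+1},\qquad v(U_n-1)\to\infty .
\]
The $U_n$ are bijective, functorial in $D$ and compatible with base change in $A$.
\end{proposition}

\begin{proof}
For a bounded map $V$ put $F_n(V)=\sum_{i=0}^{p-1}g_n^i\vp V\psi(1+\pi)^{-i}$. This map sends $(1+\pi)^i\vp y$ to $g_n^i\vp Vy$ for $0\le i<p$. If $V(1+\pi)=g_{n+1}V$, the same formula holds for $i=p$, so $F_n(V)(1+\pi)=g_nF_n(V)$. Given the first condition of the proposition, the second is thus equivalent to $U_n=F_n(U_{n+1})$. By Lemma \ref{lem:estimates} and \eqref{eq:gn},
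\[
v(F_nV)\ge p\,v(V)-C,\qquad v(F_n(1)-1)\to\infty .
\]
In particular $F_n$ does not decrease $v$ on maps with $v\ge C$.

It follows that a sequence with $W_n=F_nW_{n+1}$ and $v(W_n)\to\infty$ is zero. This proves uniqueness, and hence compatibility with base change. The same argument, applied to $hU_n-U'_nh$ for a morphism $h:D\to D'$, proves functoriality.

For existence put $Y_n=g_n-1$. For large $n$ this operator is invertible, and $v(Y_n^k-\pi^k)-k\to\infty$ as $n\to\infty$, uniformly in $k\in\Z$. Substituting $Y_n$ for $\pi$ in the coordinates, define
\begin{equation}\label{eq:Vn}
V_n(x)=\sum_j\lambda_j(x)(Y_n)\,e_j .
\end{equation}
Then $V_n(1+\pi)=g_nV_n$ and $v(V_n-1)\to\infty$. Hence $v(F_nV_{n+1}-V_n)\to\infty$. So the limit $U_n=\lim_kF_n\cdots F_{n+k-1}(V_{n+k})$ exists for every $n$, and $v(U_n-V_n)\to\infty$. This gives all three conditions. The map $U_n$ is bijective once $v(U_n-1)>0$, and $F_n$ preserves bijectivity by \eqref{eq:gn}.
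\end{proof}

Since $D^{\psi=0}=\bigoplus_{\sigma\in\Delta}\sigma j_\nu(D)$, we obtain:

\begin{corollary}\label{cor:U}
The map $U=j_\nu U_\nu:D\to D_\Delta^{\psi=0}$ is bijective, and semilinear for the isomorphism $A((\pi))\cong A((X))$ sending $\pi$ to $X$. Moreover $U\vp^{n-\nu}=j_nU_n$.
\end{corollary}

\section{Galois cohomology}\label{sec:cohomology}

Consider the complexes of $A[[X]]$-modules
\[
C_\vp(D)=[D_\Delta\xrightarrow{1-\vp}D_\Delta],\qquad C_\psi(D)=[D_\Delta\xrightarrow{\psi-1}D_\Delta],
\]
placed in degrees $1$ and $2$. The Herr complex is $R\Gamma(D)=C_\vp(D)/X$. There is an exact sequence
\begin{equation}\label{eq:ses}
0\to C_\vp(D)\xrightarrow{(\vp,1)}C_\psi(D)\xrightarrow{\ \reg\ }D_\Delta^{\psi=0}[-1]\to0,\qquad\reg=\kappa(1-\vp\psi).
\end{equation}
We call $\reg$ the \emph{regulator map}. The sign $\kappa=\pm1$ depends only on conventions for determinants, and is fixed in Lemma \ref{lem:normalised}(4).

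By Corollary \ref{cor:U}, $X$ is invertible on the last term of \eqref{eq:ses}, so $R\Gamma(D)\cong C_\psi(D)/X$. For Galois representations $C_\psi$ computes Iwasawa cohomology over the cyclotomic $\Zp$-extension. We normalise the last isomorphism as in \cite[\S4]{Nak17a}, so that it is then the usual descent isomorphism.

\begin{proposition}\label{prop:perfect}
The complex $C_\psi(D)$ is perfect over $A[[X]]$ and commutes with base change in $A$. The regulator induces an isomorphism $C_\psi(D)[1/X]\cong D_\Delta^{\psi=0}[-1]$.
\end{proposition}

\begin{proof}
For a right $A$-module $P$ put $D_P=(P((\pi))\otimes_{A((\pi))}D)^\Delta$. This is exact in $P$ and is the image of a bounded projector $e$ on $P((\pi))^m$. The operators of section \ref{sec:families} extend to $P((\pi))\otimes D$ with the same estimates. So the cones of $X$ on the complexes $C_\vp$ and $C_\psi$ formed with $D_P$ are quasi-isomorphic; call them $H(P)$. Fix a large $c$ and write $D_P^{\ge c}$ for the set where $v\ge c$.

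By Lemma \ref{lem:estimates}(1), $1-\vp$ is bijective on $D_P^{\ge c}$. So $C_\vp$ can be computed on $D_P/D_P^{\ge c}$. This quotient is the image of $e:(P((\pi))/\pi^{c+C}P[[\pi]])^m\to(P((\pi))/\pi^{c}P[[\pi]])^m$, so it commutes with direct sums in $P$. It is also $X$-power torsion. Hence $C_\vp(D)[1/X]=0$, which proves the last assertion.

Likewise $\psi$ preserves $D_P^{\ge-c}$ and is locally nilpotent on the quotient. So $C_\psi$ can be computed on $D_P^{\ge-c}$. This is the kernel of $1-e$ on $\pi^{-c}P[[\pi]]^m$, so it commutes with products in $P$. It is complete for $v$, and $X_n$ raises $v$ for large $n$. Hence $C_\psi(D)$ is derived complete for $X_n$, or equivalently for $X$.

The functor $H$ is exact, bounded and commutes with direct sums. Resolving $P$ by free modules gives $H(P)=P\otimes^{\mathbf L}_AR\Gamma(D)$. Thus $R\Gamma(D)$ has finite Tor-dimension, and tensoring with it commutes with products. By Brown's criterion \cite{Bro}, the latter property means that it is represented by a bounded above complex of finitely generated projective modules. So it is perfect.

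A derived $X$-complete complex whose reduction modulo $X$ is perfect is itself perfect, as one sees by lifting a finite projective representative successively to the rings $A[[X]]/X^k$. This applies to $C_\psi(D)$. Base change along $A\to A'$ can be checked modulo $X$, where it is the case $P=A'$ above.
\end{proof}

\begin{theorem}\label{thm:lattice}
Put $\II(D)=A[[\pi]]\otimes_{A[[X]]}C_\psi(D)[1]$, where $X\mapsto\vp^\nu(\pi)$. This is a perfect complex over $A[[\pi]]$, exact in $D$ and compatible with base change in $A$. There are natural isomorphisms
\[
\II(D)[1/\pi]\cong D,\qquad\II(D)/\pi\cong R\Gamma(D)[1].
\]
\end{theorem}

\begin{proof}
As $p$ is nilpotent, inverting $\pi$ is the same as inverting $\vp^\nu(\pi)$. So Proposition \ref{prop:perfect} and Corollary \ref{cor:U} identify $\II(D)[1/\pi]$ with $(\vp^\nu)^*D\cong D$. Also $\II(D)/\pi=C_\psi(D)[1]/X$.
\end{proof}

Let $K$ denote non-connective $K$-theory. Let $\partial:\Sigma^{-1}K(A((\pi)))\to K(A)$ be the boundary map of the localisation sequence for $A[[\pi]]\to A((\pi))$, followed by restriction of scalars of perfect $\pi$-torsion complexes to $A$. Using the product with $\pi\in K_1(\Z[\pi^{\pm1}])$, define the specialisation map
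\[
\spz=\partial(\pi\cdot-):K(A((\pi)))\to K(A).
\]

\begin{theorem}\label{thm:K}
Let $\Phi\Gamma(A)$ be the exact category of \'etale $(\vp,\Gamma)$-modules over the associative ring $A$. The map of spectra
\[
K(\Phi\Gamma(A))\to K(A),\qquad [D]\mapsto[R\Gamma(D)]+\spz[D],
\]
has a canonical null-homotopy, natural in $A$. In particular $R\Gamma=-\spz$ on $K_n(\Phi\Gamma(A))$ for all $n$. If $D=N[1/\pi]$ for a finitely generated projective $A[[\pi]]$-module $N$, we obtain a canonical path from $[R\Gamma(D)]+[N/\pi N]$ to $0$ in $K(A)$.
\end{theorem}

\begin{proof}
The boundary map is compatible with products, and the boundary of $\pi$ is the class of $\Z[\pi]/\pi$. So the composite of $K(A[[\pi]])\to K(A((\pi)))$ with $\spz$ is canonically homotopic to reduction modulo $\pi$. Applied to the exact functor $\II$, this gives $\spz[D]\simeq[\II(D)/\pi]\simeq-[R\Gamma(D)]$ as maps of spectra. Applied to $N$, it gives $\spz[D]\simeq[N/\pi N]$.
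\end{proof}

When $N$ is a projective Wach module, $N/\pi N$ is the integral $\D_{\cris}$ of \cite{BV}. The last statement is then an integral, $K$-theoretic counterpart of their isomorphism $\Theta$.

\section{Generic fibre}\label{sec:fibre}

Let $\cR$ be the Robba ring over $L$. For a closed interval $I\subset(0,\frac1{p-1})$ let $\cR^I$ be the ring of functions on the annulus $v_p(\pi)\in I$. Let $\cW$ be the open unit disc with coordinate $X$, and $\cH$ its ring of functions. Put
\[
\cW_n(I)=\{v_p(X_n)\in I\}=\{v_p(X)\in p^{\nu-n}I\}.
\]

Let $M$ be a $(\vp,\Gamma)$-module of rank $d$ over $\cR$, not necessarily \'etale. Define $\delta$, $\cL(M)$, $C_\psi(M)$ and $\reg$ as before. We use the following facts from \cite[\S\S2.2, 3, 4.4]{KPX}.
\begin{itemize}
\item On $M^I$ we have $\sigma\to1$ in operator norm as $\sigma\to1$ in $\Gamma$.
\item $C_\psi(M)$ is a perfect complex on $\cW$, whose fibre at a character $\eta^{-1}$ is $R\Gamma(M(\eta))$.
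\item Outside some closed disc, $C_\psi(M)[1]$ and $M_\Delta^{\psi=0}$ are vector bundles of rank $d$.
\item The same statements hold for families over an affinoid, compatibly with base change.
\item If $M$ is attached to an $\cO$-lattice $T$, then $C_\psi(M)=\cH\otimes_{\cO[[X]]}C_\psi(\D(T))$.
\end{itemize}

\subsection{Normalised isomorphisms}

Let $e=(e_1,\dots,e_d)$ be a basis of $M^I$. Since $g_n\to1+\pi$ in operator norm, formula \eqref{eq:Vn} defines operators $V_n$ on $M^I$ for large $n$, and $V_n\to1$. The module $(M^{I/p^n})_\Delta^{\psi=0}$ is the direct sum of the translates $\gamma_\nu^ij_n(M^I)$, $0\le i<p^{n-\nu}$. So $j_n(e)$ is a basis of the bundle $M_\Delta^{\psi=0}$ over $\cW_n(I)$ for large $n$. Moreover, for $P\in\mathrm{GL}_d(\cR^I)$,
\begin{equation}\label{eq:change}
\textstyle\bigwedge j_n(eP)=\bigl((\det P)(X_n)+o(1)\bigr)\bigwedge j_n(e),
\end{equation}
where $o(1)$ denotes functions whose supremum on $\cW_n(I)$ tends to $0$.

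Fix a basis $x$ of $\cL(M)$ and a basis $e$ of $M$ with $\bigwedge e=x$. Put $s_n(e)=\delta(p)^{-n}\bigwedge j_n(e)$.

\begin{definition}
Let $\omega:\cH\otimes_L\cL(M)\to\Det(C_\psi(M)[1])$ be an isomorphism. For large $n$ define functions $h_n$ on $\cW_n(I)$ by $\reg(\omega(x))=h_ns_n(e)$. We call $\omega$ \emph{normalised} if $h_n=1+o(1)$ for all $I$ contained in some interval $(0,r]$.
\end{definition}

By \eqref{eq:change} this does not depend on $x$ and $e$. By the maximum principle it suffices to test it on the circles $I=\{s\}$ on which $t$ has no zero.

\begin{lemma}\label{lem:normalised}
\begin{enumerate}
\item There is at most one normalised isomorphism. We denote it by $\omega(M)$.
\item Let $0\to M'\to M\to M''\to0$ be exact. If two of $\omega(M')$, $\omega(M)$, $\omega(M'')$ exist, so does the third, and $\omega(M)=\omega(M')\omega(M'')$.
\item If $\omega(M)$ exists and $\eta$ is a character of $\Gamma/\Delta$, then $\omega(M(\eta))$ is its translate by $\eta^{-1}$.
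\item If $d=1$, then $\omega(M)$ is Nakamura's $\eps$-isomorphism for the cyclotomic deformation of $M$, restricted to $\cW$.
\end{enumerate}
In particular $\omega(M)$ exists if $M$ is trianguline.
\end{lemma}

\begin{proof}
(1) The ratio of two normalised isomorphisms is a function on $\cW$ tending to $1$ at the boundary, so it is $1$.

(2) For a basis adapted to the exact sequence, the $s_n(e)$ are multiplicative, and hence so are the $h_n$.

(3) The translation preserves $\cW_n(I)$ for large $n$, and it matches the elements $s_n(e)$.

(4) The construction in \cite[\S4]{Nak17a} replaces $\cR x$ by $\cR^+x$, where $\cR^+$ is the ring of functions on the open disc. It then applies $1-\vp$ and uses the basis $(1+\pi)^{-1}x$ of $(\cR^+x)^{\psi=0}$. The other terms in it are finite-dimensional over $L$ and do not contribute near the boundary of $\cW$. So near the boundary $1-\vp$ carries the image of $x$ to $\kappa(1+\pi)^{-1}x$, for a universal sign $\kappa$. This is the sign we use in \eqref{eq:ses}. Since $s_n(x)=(1+\pi)^{-1}x$, we get $h_n=1$.
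\end{proof}

\subsection{Comparison with the integral theory}

For an \'etale module $D$ over a commutative ring, define
\[
s:\cL(D)\to\det D_\Delta^{\psi=0},\qquad s(x)=\delta(p)^{-\nu}(\det U)(x).
\]
Now let $T$ be an $\cO$-lattice in a Galois representation, let $D=\D(T)$, and let $M$ be the associated module over $\cR$. Let $\cO_\cE$ be the $p$-adic completion of $\cO((X))$ and $\cE=\cO_\cE[1/p]$. Since $\cH^\times=\cO[[X]][1/p]^\times$, every $\omega$ as above is defined over $\cO[[X]][1/p]$. We may therefore compare $\reg\circ\omega$ with $s$ over $\cE$.

\begin{proposition}\label{prop:etale}
The isomorphism $\omega$ is normalised if and only if $\reg\circ\omega=s$.
\end{proposition}

\begin{proof}
Let $\cO^r$ be the ring of series $\sum a_j\pi^j$ with $a_j\in\cO$ and $v_p(a_j)+jr\to\infty$ as $j\to-\infty$. By \cite{CC98}, for small $r$ there is a common basis $e$ of $D$ and $M$ whose $\cO^r$-span $D^r$ carries a continuous action of $\Gamma$. We may assume that $\bigwedge e=x$.

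On $\cO^r$ the Gauss valuations satisfy $v_{r'}\ge(r'/r)v_r$ for $0<r'\le r$. So for large $n$ the operator $g_n-(1+\pi)$ raises $v_{r'}$ by at least $2r'$, simultaneously for all these $r'$. Then $V_n$ is an automorphism of $D$, of $D^r$, and of $M^I$ for all $I\subset(0,r]$. Thus $s_n(e)$ is a basis both over $\cO_\cE$ and over the whole annulus $\cW_n((0,r])$.

Elements of $D^{\psi=1}$ are overconvergent \cite{CC99}. So for large $n$ the function $h_n$ is bounded on this annulus, and its Laurent series is the element of $\cE^\times$ defined by the same equation. A non-zero bounded function has finitely many zeros, and $h_{n'}/h_n$ is a unit on $\cW_{n'}((0,r])$ for $n'\ge n$. Hence $h_n$ has no zero on $\cW_n((0,r])$ for large $n$.

Write $U_n^{-1}(e)=eP_n$. Corollary \ref{cor:U} gives $s_n(e)=(\det P_n)(X_n)\,s(x)$. Therefore
\[
h_n=fu_n,\qquad f=\reg(\omega(x))/s(x)\in\cE^\times,\qquad u_n=(\det P_n)(X_n)^{-1}.
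\]
Fix $k\geq1$. By Proposition \ref{prop:U}, $u_n-1\in p^k\cO_\cE+X_n^{2k}\cO[[X]]$ for large $n$. Writing $u_n-1=\sum a_{n,j}X^j$, we get
\begin{equation}\label{eq:weak}
v_p(a_{n,j})\ge0\text{ for all }j,\qquad v_p(a_{n,j})\ge k\text{ for }j<kp^{n-\nu}.
\end{equation}
In particular $h_n\to f$ coefficientwise. If $\omega$ is normalised, then also $h_n\to1$ coefficientwise, so $f=1$.

Conversely, suppose that $f=1$. By \eqref{eq:weak}, $|h_n|=1$ near the boundary. As $h_n$ has no zeros, $|h_n|=1$ on all of $\cW_n((0,r])$. Hence $v_p(a_{n,j})+jrp^{\nu-n}\ge0$ for all $j$. Combining this with \eqref{eq:weak}, we find for $0<\tau<1$ and all $j$ that
\[
v_p(a_{n,j})+j\tau rp^{\nu-n}\ge\min\{(1-\tau)k,\ \tau rk\}.
\]
Since $k$ is arbitrary, $h_n=1+o(1)$ on $\cW_n(\{\tau r\})$.
\end{proof}

\section{Construction of the isomorphism}\label{sec:construction}

From now on $A$ is commutative. We shall use the following specialisation principle.

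\begin{lemma}\label{lem:spec}
\begin{enumerate}
\item If $p$ is nilpotent in $A$, every \'etale module over $A$ descends to a finitely generated subring. Such a ring embeds in the product of its finite local quotients.
\item Every \'etale module over a finite local ring is a specialisation of the universal one over a framed deformation ring $R^\square$. An element of $R^\square$ vanishing at all crystalline points is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stack $\mathcal X_d$ is limit preserving \cite[Lemma 3.2.19]{EG}. The embedding follows from Krull's intersection theorem.

(2) The first assertion follows from \cite{Dee}. The ring $R^\square$ is $\Zp$-flat and reduced \cite{BIP1}, and crystalline points are Zariski dense in its generic fibre \cite[Theorem 1.1]{BIP2}.
\end{proof}

\subsection{Definition of the epsilon-isomorphism}

\begin{theorem}\label{thm:det}
The isomorphism $\II(D)[1/\pi]\cong D$ identifies $\Det\II(D)$ with $A[[\pi]]\otimes_A\cL(D)\subset\det D$.
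\end{theorem}

\begin{proof}
The isomorphism $(\vp^\nu)^*D\cong D$ acts on $\cL(D)$ by $\delta(p)^\nu$. So it suffices to show that $\reg^{-1}\circ s$ identifies $A[[X]]\otimes\cL(D)$ with $\Det(C_\psi(D)[1])$. Locally on $A$ we can choose bases of these two lines. Then $\reg^{-1}\circ s$ is given by some $f\in A((X))^\times$, and we must show that the coefficients of negative powers of $X$ in $f$ and $f^{-1}$ vanish.

Everything commutes with base change. By Lemma \ref{lem:spec} we may pass first to finite local rings, then to $R^\square$, and finally to a crystalline point $R^\square\to\cO$. There $f\in\cO_\cE^\times$. After enlarging $L$ the module $M$ is trianguline, so $\omega(M)$ exists. Proposition \ref{prop:etale} shows that $\reg^{-1}\circ s=\omega(M)$. Hence $f\in\cO[[X]][1/p]^\times\cap\cO_\cE^\times=\cO[[X]]^\times$.
\end{proof}

\begin{definition}\label{def:eps}
We let $\eps_{A,\xi}(D):\cL(D)\xrightarrow{\sim}\Det(R\Gamma(D)[1])$ be the reduction modulo $\pi$ of the identification in Theorem \ref{thm:det}. Over adic rings we take the limit.
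\end{definition}

Let $T$ be any $\cO$-lattice, with associated module $M$ over $\cR$. We have just shown that $\reg^{-1}\circ s$ is an isomorphism over $\cO[[X]]$. So Proposition \ref{prop:etale} gives:
\begin{equation}\label{eq:fibre}
\omega(M)\text{ exists, and its fibre at }X=0\text{ is }L\otimes\eps_{\cO,\xi}(\D(T)).
\end{equation}

\subsection{Properties of the epsilon-isomorphism}

\begin{theorem}\label{thm:main}
Let $A$ run over all commutative rings which are complete for an ideal containing $p$, and $D$ over all \'etale $(\vp,\Gamma)$-modules over $A$. The trivialisations $\eps_{A,\xi}(D)$ of $\Det_AR\Gamma(D)\cdot\cL(D)$ have the following properties.
\begin{enumerate}
\item They commute with base change in $A$.
\item They are multiplicative in short exact sequences.
\item $\eps_{A,\xi^a}(D)=\delta(a)\,\eps_{A,\xi}(D)$ for $a\in\Zp^\times$.
\item Under Tate duality, $\eps_{A,\xi}(D)$ and $\eps_{A,\xi^{-1}}(D^\vee(1))$ satisfy the relation of \cite[Conjecture 3.4.3(vi)]{FK}.
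\item If $T$ is an $\cO$-lattice in a de Rham representation $V$, then $L\otimes\eps_{\cO,\xi}(\D(T))=\eps^{\dR}(V)$.
\end{enumerate}
They are determined by \textup{(1)} and the crystalline case of \textup{(5)}.
\end{theorem}

\begin{proof}
Properties (1) and (2) follow from Theorem \ref{thm:lattice}. The standard trivialisation is multiplicative, and in rank one it agrees with Nakamura's isomorphism \cite[\S\S3--4]{Nak17a}. So \eqref{eq:fibre} and Lemma \ref{lem:normalised} prove (5) for crystalline $V$. The general case of (5) is proved in section \ref{sec:dR}.

The cup product $R\Gamma(D)\otimes R\Gamma(D^\vee(1))\to A[-2]$ is a perfect pairing: by Lemma \ref{lem:spec}(1) this can be checked over finite fields, where it is Tate duality. Now each of (3), (4) and the uniqueness statement says that a certain unit of $A$, compatible with base change, equals $1$. By Lemma \ref{lem:spec} it suffices to check this at crystalline points. There uniqueness is clear, and (3) and (4) are known properties of $\eps^{\dR}$ \cite[\S3.3]{FK}, \cite[\S3]{Nak17a}.
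\end{proof}

\begin{remark}
The homotopy of Theorem \ref{thm:K} lifts $\eps_{A,\xi}$ in the following sense. If $A$ is artinian local, then $A[[\pi]]$ and $A((\pi))$ are local, so the fundamental groupoids of their $K$-theory are the groupoids of graded lines. This identifies $\Det\spz[D]$ with $\cL(D)$. By Theorem \ref{thm:det}, the determinant of the homotopy is then $\eps_{A,\xi}(D)$. These cases determine $\eps_{A,\xi}$ for all $A$.
\end{remark}

\section{Comparison with the standard trivialisation}\label{sec:dR}

By \cite{Ber}, and after enlarging $L$, de Rham $(\vp,\Gamma)$-modules $M$ over $\cR$ are equivalent to Weil--Deligne representations $W(M)$ together with a filtration on $\D_{\dR}(M)$. Changing the filtration does not change $M[1/t]$. We recall three facts about the standard trivialisation $\eps^{\dR}(M):\cL(M)\to\Det(R\Gamma(M)[1])$.

\begin{itemize}
\item[(a)] It is multiplicative in exact sequences, and in rank one it is the fibre of $\omega(M)$ at $X=0$ \cite{Nak17a}.
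\item[(b)] Suppose that $1-\vp$ is bijective on $\D_{\cris}(M)$ and on $\D_{\cris}(M^\vee(1))$. Then $H^0(M)=H^2(M)=0$, and the exact sequence
\[
0\to\D_{\dR}(M)/\Fil^0\xrightarrow{\exp}H^1(M)\xrightarrow{\exp^*}\Fil^0\D_{\dR}(M)\to0
\]
gives an isomorphism $\bk:\det H^1(M)\to\det\D_{\dR}(M)$. If $k_1,\dots,k_d$ are the Hodge--Tate weights, the definition \cite[\S3.1]{IN} reads
\[
\eps^{\dR}(M)^{-1}(z)=\pm\,\mathrm{Eul}(M)\prod_i\Gamma^*(k_i)^{-1}\cdot\eps(W(M))\,t^{\sum k_i}\bk(z).
\]
Here $\eps(W)$ is the Deligne--Langlands constant for the additive character given by $\xi$, and $\Gamma^*(k)$ is the leading coefficient of the $\Gamma$-function at $k$. The Euler factor depends only on $W(M)$, and is $1$ if both spaces $\D_{\cris}$ vanish. The sign depends only on the dimensions of the spaces involved.
\item[(c)] Suppose that $M[1/t]=M'[1/t]$. By the main theorem of \cite{IN} there is an $\cH$-linear isomorphism $\Det C_\psi(M)\cdot\cL(M)\cong\Det C_\psi(M')\cdot\cL(M')$ which carries $\eps^{\dR}(M(\eta))$ to $\eps^{\dR}(M'(\eta))$ for every de Rham character $\eta$ of $\Gamma/\Delta$.
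\end{itemize}

When $\omega(M)$ exists, define $c(M)\in L^\times$ by $\omega(M)|_{X=0}=c(M)\,\eps^{\dR}(M)$. In view of \eqref{eq:fibre}, we have to show that $c(M)=1$.

\subsection{Reduction to representations of the Weil group}

\begin{lemma}\label{lem:modification}
For every de Rham module $M$ the isomorphism $\omega(M)$ exists, and $c(M)$ depends only on $W(M)$.
\end{lemma}

\begin{proof}
Let $M'\subset M$ be de Rham modules with $M'[1/t]=M[1/t]$ and weights $k_i'\ge k_i$. Put $k=\sum(k_i'-k_i)$, so that $\cL(M')=t^k\cL(M)$ and $\delta'(p)=p^k\delta(p)$. Let $\omega$ and $\omega'$ be isomorphisms for $M$ and $M'$ which correspond under (c). We claim that one is normalised if and only if the other is.

Put $\nabla=-p^{-n}\log(1+X_n)\in\cH$. This is independent of $n$ and takes the value $j$ at $\chi^j$. If $j$ is a large multiple of $|\Delta|$, then (b) applies to $M(\chi^{-j})$ and $M'(\chi^{-j})$, and for both $\bk$ is the determinant of $\exp^*$. The two formulae differ only in their $\Gamma$-factors and powers of $t$. As $\Gamma^*(a+1)=a\Gamma^*(a)$ for $a\ne0$, the inclusion $M'\subset M$ gives
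\[
\omega'(t^kx)=F\,\omega(x),\qquad F=\prod_i\prod_{a=k_i}^{k_i'-1}(a-\nabla),
\]
at these points $\chi^j$. They are Zariski dense, so the formula also holds near the boundary of $\cW$.

Now let $I$ be a circle on which $t$ has no zero, and let $e'=eP$ be a basis of $M'$ with $\det P=t^k$. By \eqref{eq:change}, $s_n(e')=(-\nabla)^k(1+o(1))s_n(e)$. Also $F=(-\nabla)^k(1+o(1))$, since $|\nabla|\to\infty$ on $\cW_n(I)$. This proves the claim.

Any two modules with the same $W(M)$ contain a common third. So the existence of $\omega(M)$ and the value $c(M)$ depend only on $W(M)$.

For existence, Lemma \ref{lem:normalised} lets us assume that $W=W(M)$ is irreducible of dimension at least $2$. Choose an unramified character $\mu$ such that the Newton number $t_N$ of $W\oplus\mu$ is an integer. Give $W\oplus\mu$ a generic filtration with jumps $-j,0,\dots,0,j+t_N$. The only non-zero proper subobjects are $W$ and $\mu$, and each has Hodge number $-j$. For large $j$ the filtration is therefore weakly admissible, and it comes from a Galois representation \cite{CF}. By \eqref{eq:fibre}, $\omega$ exists for $W\oplus\mu$. By Lemma \ref{lem:normalised}(2) and (4), it exists for $W$.
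\end{proof}

By (a), $c$ is thus a homomorphism from the Grothendieck group of smooth $\overline{\mathbf Q}_p$-representations $W$ of the Weil group to $\overline{\mathbf Q}_p^\times$. It is trivial on characters. In the next two proofs, $N$ is the de Rham module with $W(N)=W$ and all weights $0$.

\begin{lemma}\label{lem:unram}
There is an integer $m$, depending on $W$, such that $c(W\otimes\unr(\lambda))=c(W)\lambda^m$ for all $\lambda\in\overline{\mathbf Q}_p^\times$.
\end{lemma}

\begin{proof}
We may assume that $W$ is irreducible of dimension at least $2$. An analytic function without zeros on $\mathbf G_m$ is a monomial, so it suffices to show that $c$ is analytic in $\lambda$.

Let $N_\lambda$ be $N$ with $\vp$ replaced by $\lambda\vp$, and let $N_B$ be the resulting family over a closed annulus $\Sp B\subset\mathbf G_m$. The bundle $(N_\lambda)_\Delta^{\psi=0}$ and the sections $s_n(e)$ do not depend on $\lambda$. Choose a boundary annulus $\mathcal A\subset\cW$ such that $C_\psi(N_B)[1]$ is a vector bundle on $\Sp B\times\mathcal A$ and $z=\reg(\omega(N)(x))$ has no zero on $\mathcal A$.

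For each $\lambda$, the function $\reg(\omega(N_\lambda)(x))/z$ on $\mathcal A$ tends to $1$ at the boundary. It equals $1$, because the Gauss valuations of a non-zero function are concave in the radius parameter. So $\reg^{-1}(z)$ is a section of $\Det(C_\psi(N_B)[1])$ over $\Sp B\times\mathcal A$, and for each $\lambda$ its restriction extends to the basis $\omega(N_\lambda)(x)$ over $\cW$. Over the product of $\Sp B$ with a large closed disc, embed this line bundle as a direct summand of a free module. The negative Laurent coefficients of the coordinates of $\reg^{-1}(z)$ vanish at every $\lambda$, hence vanish. Thus $\omega(N_\lambda)$ is analytic in $\lambda$.

So is $\eps^{\dR}(N_\lambda)$, by (b). Indeed, the spaces $\D_{\cris}$ vanish and the $H^1(N_\lambda)$ form a vector bundle. The map $\exp^*$ is given by localising a cocycle at $\pi=\xi_n-1$ \cite[\S2.2]{IN}, so it is defined over $B$. Finally $\eps(W\otimes\unr(\lambda))$ is a monomial in $\lambda$.
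\end{proof}

\subsection{Highly ramified twists}

\begin{lemma}\label{lem:ramified}
Let $\eta$ run over the characters of finite order of $\Gamma/\Delta$. Then $c(W\otimes\eta)\to1$ as the conductor of $\eta$ tends to infinity.
\end{lemma}

\begin{proof}
Fix a large $m$. For $k\ge m$, localisation at $\pi=\xi_k-1$ followed by reduction modulo $t$ gives $\Gamma$-equivariant maps $\iota_k$ with values in $\Qp(\xi_k)\otimes_{\Qp}\D_{\dR}(N)$. They satisfy $\iota_{k+1}\vp=\iota_k$. Let $\eta$ have conductor $p^k$, where $k=n+m$ and $n\ge m$ is large. Then $\eta^{-1}$ lies in $\cW_n(I)$ for the fixed circle $I=\{v_p(\xi_m-1)\}$, and (b) applies to $N(\eta)$ with $\mathrm{Eul}=1$. Put
\[
\ell_\eta(y)=\sum_{a\in(\Z/p^k)^\times}\eta(a)\,\sigma_a\iota_k(y).
\]

By the explicit formula for the dual exponential (\cite{CC99}, \cite[\S2.2]{IN}), the image in $H^1(N(\eta))$ of $y\in N^{\psi=1}$ has dual exponential $u_k\ell_\eta(y)$, where $u_k\in\Qp^\times$ does not depend on $N$. We have $\ell_\eta(\vp y)=0$, since $\iota_{k-1}(y)$ is fixed by $1+p^{k-1}\Zp$. So $\exp^*=\kappa u_k\,\ell_\eta\circ\reg$.

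Next, $\ell_\eta(j_ny)=\sum_a\eta(a)\xi_k^{-a}\sigma_a\iota_m(y)$. Apply the multiplication map $\Qp(\xi_k)\otimes L\to\Cp$. There is a unit $a_\eta$ modulo $p^m$ with $\eta(1+p^nb)=\xi_m^{a_\eta b}$ for all $b$. Summing over cosets of $1+p^n\Zp$ shows that only $a\equiv a_\eta\bmod p^m$ contribute. Hence
\[
\ell_\eta(j_ny)=G(\eta)\,\sigma_{a_\eta}\iota_m(y),\qquad G(\eta)=\sum_a\eta(a)\xi_k^{-a}.
\]
Taking determinants, $\bk$ sends the fibre of $\omega(N)(x)$ at $\eta^{-1}$ to
\[
h_n(\eta^{-1})\,\delta(p)^{-n}\bigl(\kappa u_kG(\eta)\bigr)^d\sigma_{a_\eta}\iota_m(x).
\]
By (b) and Lemma \ref{lem:normalised}(3), it follows that $c(W\otimes\eta)=h_n(\eta^{-1})\,\eps(W\otimes\eta)\,b$, where $b$ depends only on $d$, $\det W$, $m$ and $\eta$.

Apply this also to $W'=\det W\oplus1^{d-1}$, for which $c=1$ and $h_n=1$. By \cite[Lemme 4.16]{Del}, two representations with the same dimension and determinant have the same $\eps$-constant after any sufficiently ramified twist. So $c(W\otimes\eta)=h_n(\eta^{-1})$ for large $n$, and this tends to $1$.
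\end{proof}

\subsection{Induced characters}

Let $K/\Qp$ have degree $d>1$, and assume that $L$ contains all conjugates of $K$. Let $q$ be the order of the residue field of $K$. Fix a uniformiser $\varpi$, a Lubin--Tate group for it, and a generator $(z_n)$ of its Tate module, with period $t_\varpi\in\mathbf B_{\dR}^+$. Through the Lubin--Tate character $\chi_\varpi:G_K\to\cO_K^\times$ we regard characters of $\cO_K^\times$ as characters of $G_K$.

Let $\fX$ be the smooth rigid curve of locally $K$-analytic characters of $\cO_K^\times$ \cite{ST}. Over $\Cp$, its connected components are the fibres of restriction to the roots of unity $\mu(K)$. Indeed, the logarithm embeds $\cO_K^\times/\mu(K)$ with finite index in a fractional ideal. So each fibre is an image of the character variety of that ideal, which is an open disc by \cite{ST}.

For $\rho\in\fX$ let $E_\rho$ be the character $\rho^{-1}\chi$ of $G_K$, with basis $w$, and put $V_\rho=\Ind E_\rho$. Call $\rho$ \emph{classical} if $\rho=\theta\chi_\varpi^r$ with $r\ge1$ and $\theta\ne1$ of finite order. In that case
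\begin{equation}\label{eq:WD}
W(V_\rho)=\Ind\alpha,\qquad\alpha|_{\cO_K^\times}=\theta^{-1},\qquad\alpha(\varpi)=\varpi^r/q .
\end{equation}
Each classical $\rho$ is the limit of the classical points $\rho\chi_\varpi^{(q-1)p^j}$ as $j\to\infty$.

\begin{lemma}\label{lem:LT}
There are $\beta\in\cO_K^\times$, constants $b_r\in\Cp^\times$ and a meromorphic function $C$ on $(\fX\smallsetminus\{1\})_{\Cp}$ with the following property. At each classical point $\rho=\theta\chi_\varpi^r$, the function $C$ is finite and non-zero, and $c(V_\rho)=b_r\theta(\beta)C(\rho)$.
\end{lemma}

\begin{proof}
For $\rho\ne1$ we have $H^0(K,E_\rho)=H^2(K,E_\rho)=0$. So the spaces $H^1(K,E_\rho)=H^1(\Qp,V_\rho)$ form a vector bundle of rank $d$, dual to the one formed by the $H^1(K,\rho)$. We construct $d$ sections of it.

Let $\tau:K\to L$ be an embedding other than the inclusion. The $\tau$-Sen weight of $\rho$ vanishes identically on $\fX$. By Sen theory in families \cite[\S4.1]{BC}, the spaces $S_\tau(\rho)=H^0(K,\Cp\otimes_{K,\tau}\rho)$ form a line bundle, dual to $S_\tau(\rho^{-1})$. Cup product with $\log\chi$ identifies it with $H^1(K,\Cp\otimes_{K,\tau}\rho)$. Transposing the resulting map $H^1(K,\rho)\to S_\tau(\rho)$ gives a map of bundles
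\[
\exp_\tau:S_\tau(\rho^{-1})\to H^1(K,E_\rho).
\]
At a classical point we have transposed a component of $\exp^*$. So up to sign $\exp_\tau$ is the Bloch--Kato exponential on the $\tau$-component $t^{-1}S_\tau(\rho^{-1})(1)$ of $\D_{\dR}(E_\rho)$. These $d-1$ components make up $\D_{\dR}/\Fil^0$.

Choose local bases $y_\tau$ of the $S_\tau(\rho^{-1})$ and put $Y=\bigwedge_\tau\exp_\tau(y_\tau)$. Let $\overline Y$ be the exterior product of the images of the $y_\tau$ under
\[
H^0(K,\Cp\otimes_{\Qp}E_\rho(-1))=H^0(\Qp,\Cp\otimes_{\Qp}V_\rho(-1))\xrightarrow{\otimes\xi}\Cp\otimes_LV_\rho .
\]
Both $Y$ and $\overline Y$ are analytic in $\rho$.

Let $u$ be a norm-compatible system of units in the Lubin--Tate tower. Its Kummer class gives an analytic section $u_\rho\in H^1(K,E_\rho)$. For fixed $\rho\ne1$ these classes span $H^1(K,E_\rho)$. Indeed, $H^2_{\rm Iw}(\Zp(1))$ and the quotient of $H^1_{\rm Iw}(\Zp(1))$ by the units are both $\Zp$, so they are supported at $\rho=1$.

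Let $g_u$ be the Coleman power series of $u$ and $\partial$ the invariant derivation. Let $\rho=\theta\chi_\varpi^r$ be classical, with $\theta$ of conductor $\varpi^n$. Kato's explicit reciprocity law \cite[Chapter II, Theorem 2.1.7]{Kat} (see also \cite{SV}), followed by corestriction, gives
\[
\exp^*(u_\rho)=\frac{\varpi^{-nr}}{(r-1)!}\sum_{a\in(\cO_K/\varpi^n)^\times}\theta^{-1}(a)\,(\partial^r\log g_u)([a]z_n)\cdot t_\varpi^rt^{-1}w .
\]
By $p$-adic Fourier theory \cite{ST}, $\partial\log g_u$ corresponds to a $K$-analytic distribution $\mu_u$ on $\cO_K$ with
\[
(\partial^r\log g_u)([a]z_n)=\Omega^{r-1}\int_{\cO_K}y^{r-1}\Psi(ay/\varpi^n)\,d\mu_u(y).
\]
Here $\Omega\in\Cp^\times$ is a fixed period, and $\Psi$ is a fixed character of $K/\cO_K$ which is non-trivial on $\varpi^{-1}\cO_K$. The sum in Kato's formula therefore equals
\[
\Omega^{r-1}\,\Phi_u(\rho)\sum_a\theta^{-1}(a)\Psi(a/\varpi^n),\qquad\Phi_u(\rho)=\int_{\cO_K^\times}\rho(y)y^{-1}d\mu_u(y),
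\]
and $\Phi_u$ is analytic on $\fX_{\Cp}$.

The $\eps$-constants are inductive in degree zero, and replacing the additive character $\Psi(y)$ by $\Psi(by)$ multiplies $\eps(\alpha)$ by $\alpha(b)|b|^{-1}$. So \eqref{eq:WD} gives
\[
\eps(W(V_\rho))=b_r'\,\theta(\beta)\,(\varpi^r/q)^n\sum_a\theta(a)\Psi(-a/\varpi^n),
\]
with a fixed $\beta\in\cO_K^\times$ and with $b_r'$ independent of $\theta$. The product of the two Gauss sums is $q^n$, so all dependence on $n$ cancels in formula (b). Reading that formula modulo $t$, we get
\[
\eps^{\dR}(V_\rho)^{-1}(Y\wedge u_\rho)=b_r\,\theta(\beta)\,\Phi_u(\rho)\cdot\overline Y\wedge w\quad\text{in }\Cp\otimes_L\det V_\rho,
\]
where $b_r\neq0$ depends only on $r$.

On the other hand, apply Definition \ref{def:eps} to the induction of the universal character over $\cO[[\cO_K^\times]]$. This shows that $\eps_{\cO,\xi}(V_\rho)^{-1}(Y\wedge u_\rho)$ is an analytic section of $\Cp\otimes_L\det V_\rho$. Put
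\[
C(\rho)=\frac{\Phi_u(\rho)\cdot\overline Y\wedge w}{\eps_{\cO,\xi}(V_\rho)^{-1}(Y\wedge u_\rho)} .
\]
This does not depend on the $y_\tau$. Given a classical point, we can choose $u$ with $Y\wedge u_\rho\ne0$ there, and then $c(V_\rho)=b_r\theta(\beta)C(\rho)$. On a given component, two such choices of $u$ give functions which agree at all classical points outside a discrete set. As classical points accumulate, the functions coincide.
\end{proof}

\begin{proposition}\label{prop:induced}
For every ramified smooth character $\alpha$ of $K^\times$ we have $c(\Ind\alpha)=1$.
\end{proposition}

\begin{proof}
Let $\theta\ne1$ have finite order. Unramified characters of $K^\times$ extend to the Weil group of $\Qp$. So Lemma \ref{lem:unram} gives $c_\theta\ne0$ and $m_\theta\in\Z$ such that
\begin{equation}\label{eq:monomial}
c(\Ind\alpha)=c_\theta\,(q\alpha(\varpi))^{m_\theta}\quad\text{whenever }\alpha|_{\cO_K^\times}=\theta^{-1}.
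\end{equation}

Let $\theta_1$ have finite order and be trivial on $\mu(K)$, with $\theta\theta_1\ne1$. By Lemma \ref{lem:LT} and \eqref{eq:WD}, the meromorphic function $Q(\rho)=\theta_1(\beta)C(\rho\theta_1)/C(\rho)$ satisfies
\[
Q(\theta\chi_\varpi^r)=(c_{\theta\theta_1}/c_\theta)\,\varpi^{r(m_{\theta\theta_1}-m_\theta)}.
\]
For $r=1+(q-1)p^j$ and $j\to\infty$ the left side has the finite non-zero limit $Q(\theta\chi_\varpi)$. Hence $m_{\theta\theta_1}=m_\theta$. So $Q$ is constant along this sequence, and therefore on the whole component of $\theta\chi_\varpi$. We conclude:
\begin{equation}\label{eq:ratio}
m_\theta\text{ depends only on }\theta|_{\mu(K)},\qquad c_{\theta\theta_1}/c_\theta\text{ depends only on }\theta_1\text{ and }\theta|_{\mu(K)}.
\end{equation}

Now let $\eta$ be as in Lemma \ref{lem:ramified}, and let $\theta_\eta$ be the restriction of $\eta^{-1}\circ N_{K/\Qp}$ to $\cO_K^\times$. It is trivial on $\mu(K)$, and its order tends to infinity with the conductor of $\eta$. By Lemma \ref{lem:ramified}, $c(\Ind(\alpha\unr(\lambda))\otimes\eta)\to1$ for each fixed $\lambda$. By \eqref{eq:monomial} and \eqref{eq:ratio}, this quantity is $\lambda^{m_\theta}$ times its value at $\lambda=1$. Hence $m_\theta=0$, and $c_{\theta\theta_\eta}\to1$.

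Fix $\eta_1$ of large conductor. By \eqref{eq:ratio},
\[
c_{\theta\theta_{\eta_1}}/c_\theta=c_{\theta\theta_{\eta\eta_1}}/c_{\theta\theta_\eta},
\]
and the right side tends to $1$ as the conductor of $\eta$ grows. So $c_\theta=c_{\theta\theta_{\eta_1}}$. Letting the conductor of $\eta_1$ grow now gives $c_\theta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(5)]
Every irreducible representation of the Weil group is an unramified twist of one with finite image. By Brauer's theorem it suffices to show that $c(\Ind\alpha)=1$ for all finite $K/\Qp$ and all smooth characters $\alpha$ of $K^\times$. We use induction on $[K:\Qp]$. The case $K=\Qp$ is (a), and ramified $\alpha$ are covered by Proposition \ref{prop:induced}.

If $\alpha$ is unramified, then $\Ind\alpha$ is an unramified twist of $\Ind1$. By a theorem of Uchida and van der Waall \cite{Uch,vdW}, a transitive permutation representation of a finite solvable group is the sum of the trivial representation and of monomial representations. Finite Galois groups over $\Qp$ are solvable, and these monomial summands have dimension less than $[K:\Qp]$. The inductive hypothesis finishes the proof.
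\end{proof}

\section{Application to deformation rings and moduli stacks}\label{sec:applications}

Let $G=\Gal(K_\infty/\Qp)$ for an abelian $p$-adic Lie extension $K_\infty/\Qp$, and write $\Lambda_R(G)=R[[G]]$.

\begin{corollary}\label{cor:BV}
Let $R$ be any complete noetherian local $\Zp$-algebra with finite residue field, and $M$ any family of $G_{\Qp}$-representations over $R$. There is an isomorphism
\[
\Det_{\Lambda_{\widetilde R}(G)}(0)\xrightarrow{\ \sim\ }\Lambda_{\widetilde R}(G)\otimes_{\Lambda_R(G)}\bigl\{\Det R\Gamma_{\rm Iw}(K_\infty,M)\cdot\Det(\Lambda_R(G)\otimes_RM)\bigr\}
\]
which commutes with base change in $R$ and equals $\eps^{\dR}$ at every de Rham specialisation. With the same normalisation of $\eps^{\dR}$, it agrees with the isomorphism of \cite{BV} whenever that is defined. If two families are isomorphic modulo an ideal of $R$, their $\eps$-isomorphisms are congruent modulo that ideal.
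\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the representation $\Lambda_R(G)\otimes_RM$ and use Shapiro's lemma. The congruence is base change to the quotient ring. In the setting of \cite{BV}, $R$ is reduced and $\Zp$-flat and $M$ is crystalline. Both isomorphisms then equal $\eps^{\dR}$ at every pair consisting of a point $R\to\cO$ and a character of finite order of $G$. These specialisations separate the elements of $\Lambda_{\widetilde R}(G)$.
\end{proof}

This answers the congruence question in the introduction of \cite{BV}, with no hypothesis on the representations or on their deformation rings.

For a finite extension $K/\Qp$, let $\mathcal X_{K,d}$ be the Emerton--Gee stack of $K$, with universal module $D$. Its deformation theory is governed by $R\Gamma(\operatorname{ad}D)$ \cite[\S5.1]{EG}, and we call $\Det R\Gamma(\operatorname{ad}D)$ its virtual canonical bundle.

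\begin{corollary}\label{cor:stack}
On $\mathcal X_{\Qp,d}$ there is a canonical isomorphism of line bundles $\Det R\Gamma(D)\cong\Det R\Gamma(\det D)$. For all $K$ and $d$, the virtual canonical bundle of $\mathcal X_{K,d}$ is trivial.
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm:main}, since $\cL(D)$ and $\cL(\det D)$ have the same underlying line bundle. For the second, Shapiro's lemma and Theorem \ref{thm:main} identify the bundle with $\cL(\Ind\operatorname{ad}D)^{-1}$. The determinant of $\Ind\operatorname{ad}D$ is the product of $\det(\Ind1)^{\otimes d^2}$ and the norm of $\det\operatorname{ad}D$. As $\det\operatorname{ad}D$ is trivial, the bundle is pulled back from $\operatorname{Spf}\Zp$.
\end{proof}

\section{Relation to Nakamura's work}\label{sec:nakamura}

Nakamura \cite{Nak17a} attaches an $\eps$-isomorphism to a trianguline family together with a triangulation, by multiplying his isomorphisms for the graded pieces. For certain crystalline families, Bellovin and Venjakob showed that it is integral and independent of the triangulation. The crystalline hypothesis is not needed.

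\begin{corollary}
Let $M$ be a family over $R$ as in Corollary \ref{cor:BV}, and let $R\to B$ be a continuous map to a reduced affinoid algebra over which $M$ is trianguline. For every triangulation, Nakamura's isomorphism is the base change of $\eps_{R,\xi}(\D(M))$.
\end{corollary}

\begin{proof}
As $B$ is reduced, this can be checked at the points of $\Sp B$. There it follows from \eqref{eq:fibre} and Lemma \ref{lem:normalised}(2) and (4).
\end{proof}

\end{document}
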